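\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\m{\mathfrak m}
\def\one{\mathbf 1}
\def\half{\tfrac12}
\def\Aq{A_{\mathfrak q}(\lambda)}

\begin{document}

\title{Algebraic Families of Induced Modules and the Unitary Dual of $U(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the unitary dual of $U(p,q)$ for all $p$ and $q$. Inducing an irreducible Harish-Chandra module together with characters of $GL(k,\C)$ produces one-parameter algebraic families. We show that a module with real infinitesimal character is unitary precisely when two integral modules extracted from its Langlands parameter are weakly fair $\Aq$ modules, and the first reducibility points of these families are simple, are separated from one another, and obey a parity rule. The proof uses the Jantzen filtration, a contraction of the graded Hecke algebra of type $B$, and the work of Atobe and M\'inguez on $p$-adic groups.
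\end{abstract}

\section{Introduction}

In \cite{BHS} Bernstein, Higson and Subag extracted unitary representations from algebraic families of Harish-Chandra modules by forming Jantzen quotients and keeping those whose hermitian forms are definite. Their family of groups joins $SU(1,1)$ to $SU(2)$, and there definiteness can be read from a product formula. A similar family joins $U(p,q)$ to $U(p+q)$ \cite{BHS0}, but to say which Jantzen quotients are definite on its noncompact side one needs the unitary dual of $U(p,q)$. In this paper we shall determine that dual.

By \cite[Theorem 16.10]{Knapp} and Vogan's classification for $GL(k,\C)$ \cite{Vogan}, it is enough to treat an irreducible module $X$ with real infinitesimal character. To each character $u=(\det/|\det|)^m$ of each group $GL(k,\C)$ we attach the algebraic family of induced modules
\[
u\,|\det|^{2s}\rtimes X
\]
for $U(p+k,q+k)$, and we record the points of $[0,\half)$ at which it is reducible. The theorem in Section~\ref{statement} says that $X$ is unitary if and only if four conditions hold. First, two modules with integral infinitesimal character that are read off from the Langlands parameter of $X$ must be weakly fair $\Aq$ modules. Second, the positive reducibility points must be simple. Third, reducibility points of neighboring characters must add up to at least $\half$. Fourth, a certain count of Langlands exponents must be even at each reducibility point. None of the conditions mentions a hermitian form.

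Among the groups $U(p,q)$, the unitary dual was previously known in real rank at most two; see Knapp and Speh \cite{KS} and Wong and Zhang \cite{WZ}. For general real groups, the algorithm of \cite{ALTV} and the Hodge-theoretic criterion of \cite{DV} decide the unitarity of any single module. Our parity rule extends the interlacing conditions found for spherical representations by Barbasch \cite{Barbasch} and for generic representations by Lapid, Mui\'c and Tadi\'c \cite{LMT}. For recent $p$-adic work outside the integral case, see \cite{HJLLZ,Lo}.

Our method is to induce $X$ together with a large unitary representation of a general linear group. This does not affect unitarity, and it can be done so that every composition factor becomes an explicit deformation of a unitarily induced module. What remains is to compare the signs of the forms on these factors. We compute the signs in a graded Hecke algebra, using the functor of Etingof, Freund and Ma \cite{EFM}, whose compatibility with hermitian forms was noticed by Ciubotaru and Trapa \cite{CT}. There a module splits according to the classes of its exponents modulo $\Z$, and each nonintegral class can be studied separately, in a contraction of the Hecke algebra. Other comparisons between real and $p$-adic groups of this kind appear in \cite{CW,DHXZ}. The use of unique factorization goes back to Tadi\'c \cite{Tadic86}, and the use of auxiliary Speh representations to \cite{LM,AM}. Our monomials are modeled on the cluster monomials of \cite{HL,KKKO}.

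The deepest external input is the theorem of Atobe and M\'inguez recalled in Section~\ref{AM}. It rests on Arthur's endoscopic classification \cite{Arthur}, and our result inherits that dependence. As one step we deduce from it the integral case, which was conjectured by Vogan \cite{Trapa}.

\section{Families of induced modules}

In this section we fix notation, state the classification, and recall two ways of keeping track of hermitian forms.

\subsection{Langlands parameters}

Put $n=p+q$. Modules for $U(p,q)$ will be Harish-Chandra modules of finite length, and irreducible modules will have real infinitesimal character. Since there is a compact Cartan subgroup, each irreducible module carries an invariant hermitian form, unique up to a real factor. We view an infinitesimal character as a multiset of $n$ numbers, its \emph{entries}. Those of the trivial module are $\frac{n-1}2,\dots,\frac{1-n}2$. A module is \emph{integral} if its entries lie in $\frac{n-1}2+\Z$.

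For $m\in\Z$ and $k\ge1$ let $u(m,k)$ be the character $(\det/|\det|)^m$ of $GL(k,\C)$. We call these characters \emph{vertices}. The \emph{neighbors} of $u(m,k)$ are $u(m\pm1,k)$ and $u(m,k\pm1)$, omitting $u(m,0)$. A vertex is \emph{good} if $m+k\equiv n$ modulo $2$, and otherwise it is \emph{bad}. Write $u_s=u\,|\det|^{2s}$, and denote normalized parabolic induction by $\times$ for general linear groups and by $\rtimes$ for unitary groups. A factor $u(m,k)_s$ contributes the entries $\frac m2\pm(s+j)$, where $j=\frac{1-k}2,\dots,\frac{k-1}2$.

Each irreducible module $X$ is the unique irreducible quotient of a module
\begin{equation}\label{standard}
u(m_1,1)_{\nu_1}\times\dots\times u(m_r,1)_{\nu_r}\rtimes\sigma ,
\qquad \nu_1\ge\dots\ge\nu_r\ge0 ,
\end{equation}
in which $\sigma$ is a limit of discrete series and $\nu_j=0$ only if $u(m_j,1)$ is bad. The \emph{class} of the pair $(m_j,\nu_j)$ is the distance from $\frac{m_j}2+\nu_j$ to $\frac{n-1}2+\Z$. It lies in $[0,\half]$.

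A module $\Aq$ is cohomologically induced from a character of a subgroup $\prod U(p_i,q_i)$. Each factor contributes a string of consecutive entries, and the module is \emph{weakly fair} if the midpoints of the strings are weakly dominant for $\mathfrak q$. In this range cohomological induction vanishes outside one degree, and $\Aq$ is unitary and is irreducible or zero; see \cite{KV} and \cite[Section 3]{Trapa}.

\subsection{The classification}\label{statement}

We attach two integral modules to $X$. Let $X_0$ be the Langlands quotient obtained from \eqref{standard} by keeping only the pairs of class $0$. Next let $R$ bound the absolute values of the entries of $X$, and fix an integer $M\ge2R+3$ whose parity is opposite to that of $n$. Let $X^\sharp$ be the Langlands quotient obtained by keeping only the pairs of class $\half$ and replacing $\sigma$ with the trivial module $\one_M$ of the compact group $U(M)$. It is integral because of the parity of $M$. (The pairs with $\nu_j=0$ induce irreducibly with $\one_M$; see Section~\ref{monomials}.)

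\begin{defn}
Let $u=u(m,k)$. A number $s\in[0,\half)$ is a \emph{reducibility point} of $u$ if $u_s\rtimes X$ is reducible. It is \emph{simple} if $u_s\rtimes Y$ is irreducible for every composition factor $Y$ of $u_s\rtimes X$. Put
\[
n(u,s)=\delta(u)+\#\bigl\{\,j : (m_j,\nu_j)\text{ has nonzero class},\ m_j=m,\ |\nu_j-\tfrac k2|<\half-s\,\bigr\},
\]
where $\delta(u)$ is $1$ if $u_{1/2}\rtimes X_0$ is reducible and is $0$ otherwise.
\end{defn}

\begin{theorem}
An irreducible module $X$ for $U(p,q)$ with real infinitesimal character is unitary if and only if the following conditions hold.
\begin{enumerate}[\rm (a)]
\item The modules $X_0$ and $X^\sharp$ are weakly fair $\Aq$ modules.
\item Every positive reducibility point of every vertex is simple.
\item If $s$ and $s'$ are reducibility points of two neighboring vertices, then $s+s'\ge\half$.
\item If $s$ is a reducibility point of $u$, then $n(u,s)$ is even.
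\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{proof}. It shows that the conditions need only be tested at the finitely many vertices whose entries lie in $[-R,R]$. We say that these vertices are \emph{in range}.

\subsection{Widths and signed multiplicities}\label{width}

A rational, generically invertible family of intertwining operators has a Jantzen filtration at each point $s_0$ \cite[Section 4]{BHS}. Its \emph{width} at $s_0$ is the difference between the largest and smallest indices of nonzero Jantzen quotients. The width is zero if the fiber is irreducible. It is unchanged by parabolic induction and by composition with families of width zero. Suppose that the operators define hermitian forms that are positive on one side of $s_0$. Then all the Jantzen quotients are positive, for the coordinate that is positive on that side. On the other side the forms are definite if the width is zero, and indefinite if the width is one.

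Now let $Y$ be a module with a nondegenerate invariant form, and let $Y'$ be a maximal isotropic submodule. Then $Y'^\perp/Y'$ is an orthogonal sum of irreducible modules. After fixing a form on each irreducible module and counting the summands with signs, we obtain \emph{signed multiplicities} (compare \cite{ALTV}). They are compatible with exact functors that respect forms. The form on $Y$ is positive if and only if all the composition factors are unitary and, relative to their positive forms, the signed multiplicities equal the ordinary ones. Finally, if $U$ is unitary, then the induced form on $U\rtimes Y$ is definite if and only if the form on $Y$ is.

\section{Passage to Hecke algebras}

In this section we shall transfer modules for $U(p,q)$ to a graded Hecke algebra, and then settle the integral case.

\subsection{Graded Hecke algebras and Speh modules}\label{speh}

Let $W$ be the group of signed permutations of $N$ letters, with simple reflections $s_1,\dots,s_{N-1},\xi$ and longest element $w_0=-1$. The algebra $\mathbb H_N(c)$ is generated by $W$ and commuting elements $x_1,\dots,x_N$, with
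\[
x_is_i-s_ix_{i+1}=1,\qquad x_N\xi+\xi x_N=2c ,
\]
and with each simple reflection commuting with the coordinates that it fixes. Modules will be finite-dimensional. Their \emph{weights} are the joint eigenvalues of the $x_i$, and the coordinates of the weights are their \emph{exponents}. A hermitian form is \emph{invariant} if $W$ acts unitarily and $x_i^*=w_0x_iw_0$. Every irreducible module with real exponents has such a form \cite{BM}. We write $\times$ for induction among the type $A$ subalgebras, generated by the $x_i$ and $s_i$, and $\rtimes$ for induction to $\mathbb H_N(c)$. The one-dimensional module of $\mathbb H_0$ is $\one$.

The \emph{Speh module} $u[a,k]_s$ is the Specht module of the rectangle with $k$ rows of length $a$, made into a type $A$ module by letting $x_1$ act as $\frac{a-k}2-s$. We call $z=u[a,k]=u[a,k]_0$ a vertex too. It is \emph{good} if $a+k$ is odd, and its neighbors are
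\[
z^N=u[a,k+1],\quad z^S=u[a,k-1],\quad z^E=u[a+1,k],\quad z^W=u[a-1,k],
\]
empty rectangles being omitted. The modules $z_s\rtimes\pi$ and $z_{-s}\rtimes\pi$ have the same composition factors. We need the following facts \cite{Tadic86,Tadic95,LM}.
\begin{enumerate}[\rm (S1)]
\item A product of modules $u[a_i,k_i]_{s_i}$ is irreducible if for all $i$ and $j$
\[
|s_i-s_j|<1+\half|a_i-a_j|+\half|k_i-k_j| .
\]
\item The composition factors of $z_{1/2}\times z_{-1/2}$ are $z^N\times z^S$ and $z^E\times z^W$.
\item The type $A$ Grothendieck ring is the polynomial ring on the \emph{segments} $u[a,1]_\nu$, and each Speh module is prime in it. If $s>0$ and $\nu=s+\frac{k-1}2$, then by the determinantal formula
\[
u[a,k]_s-u[a,1]_\nu\times u[a,k-1]_{s-1/2}
\]
is a polynomial in segments $u[a',1]_{\nu'}$ with $|\nu'|<\nu$.
\end{enumerate}

\subsection{The functor}\label{functor}

Let $V=V_+\oplus V_-$ be the defining representation of $U(p,q)$, and let $\chi=\det^e\boxtimes\det^f$ be a character of $K=U(p)\times U(q)$. Put $L=-e-f$ and $c=\half(e-f+p-q)$, and define
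\[
F(X)=\bigoplus_N\operatorname{Hom}_K\bigl(\chi,\,X\otimes(V^*)^{\otimes N}\bigr).
\]
If $X$ has a central character, then at most one $N$ contributes. The symmetric group permutes the factors $V^*$, and $\xi$ acts on the last of them, as $\pm1$ on $V_\pm^*$. Normalize the Casimir element so that it acts as the sum of the squares of the entries, let $C_i$ be its action on $X\otimes(V^*)^{\otimes i}$, and put
\[
x_i=\half(C_{i-1}-C_i+L)=\half(L-n)-\sum_{0\le j<i}\Omega_{ji},
\qquad \Omega=\sum E_{ab}\otimes E_{ba}.
\]
This defines an action of $\mathbb H_N(c)$ \cite{EFM,CT}. The last relation holds because a computation with the Casimir element of $K$ shows that the part of $x_N$ commuting with $\xi$ is $c\,\xi$. The operator $x_i$ has eigenvalue $\ell+\frac{L-1}2$ where the $i$th factor $V^*$ lowers an entry $\ell$ to $\ell-1$.

\begin{proposition}
The functor $F$ is exact and carries invariant forms to invariant forms. Let $X$ be irreducible.
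\begin{enumerate}[\rm (i)]
\item $F(X)$ is irreducible or zero. If it is nonzero, then it determines $X$ among irreducible modules with the same entries.
\item Fix $c$. Then $F(X)\ne0$ for large $L$, uniformly among modules with a common lower bound on their entries, and $X$ is unitary if and only if $F(X)$ is unitary for all large $L$.
\item If $m+L>0$, then $F(u(m,k)_s\rtimes X)\cong u[m+L,k]_s\rtimes F(X)$. When $s=0$ this respects the induced forms.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $V^*$ the inner product that is invariant under the compact form $U(n)$. Then $\Omega_{ji}^*=w_0\Omega_{ji}w_0$, so the product form on $F(X)$ is invariant. Its signature records the signatures of those $K$-types of $X$ that occur in $\chi\otimes V^{\otimes N}$, and any given $K$-type of $X$ occurs once $L$ is large. This proves (ii); the uniformity follows from the formula for lowest $K$-types.

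The $N$th summand of $F$ is represented by a projective $(\mathfrak g,K)$-module. The endomorphism algebra of that module is filtered, with associated graded algebra $(S(\mathfrak p)\otimes\operatorname{End}V^{\otimes N})^K$. By the first fundamental theorem for $GL_p\times GL_q$, the latter is generated by $W$, the symbols of the $x_i$, and the traces of even powers of the generic element of $\mathfrak p$. These traces are symbols of central elements. So the endomorphism algebra is generated by $\mathbb H_N(c)$ and the center of the enveloping algebra, which gives (i).

For (iii), filter $V^*$ under the parabolic subgroup, with subquotients $V_1,V_0,V_2$ in increasing order. Here $GL(k,\C)$ acts on $V_1$ by complex conjugate matrices, and the grading operator of $V^*$ interchanges $V_1$ and $V_2$. By Frobenius reciprocity the left side of (iii) is
\[
\operatorname{Hom}_{U(k)\times K}\bigl(\chi,\ u(m,k)\otimes X\otimes(V_1\oplus V_0\oplus V_2)^{\otimes N}\bigr).
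\]
The center of $U(k)$ forces exactly $d=k(m+L)$ factors to lie in $V_1\oplus V_2$. So as a $W$-module, and with its form when $s=0$, this space is induced from the part $E$ belonging to $V_1^{\otimes d}\otimes V_0^{\otimes(N-d)}$. The $x_i$ preserve the lexicographic filtration by words in $V_1,V_0,V_2$, and act on its subquotients through the Casimir element of the Levi subgroup. Words preceding ours contain more than $d$ copies of $V_1$ and contribute nothing. Hence $E$ is stable under the $x_i$, and by Schur--Weyl duality it is $u[m+L,k]_s\otimes F(X)$.
\end{proof}

\subsection{The theorem of Atobe and M\'inguez}\label{AM}

Modules for $\mathbb H_N(\half)$ with real exponents are the same as representations of split $p$-adic $SO(2N+1)$ supported on positive unramified characters \cite{Lusztig}. The equivalence respects parabolic induction and Jacquet modules, and it respects unitarity by the work of Barbasch and Moy \cite{BM}. A module has \emph{good parity} if its exponents lie in $\half+\Z$. The \emph{good parity part} of an irreducible module is obtained by deleting from its Langlands data all segments whose exponents do not lie in $\half+\Z$.

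\begin{theorem}[{\cite[Theorems 3.1 and 4.1]{AM}; for (ii) see also \cite{HJLLZ}}]
\leavevmode
\begin{enumerate}[\rm (i)]
\item The good parity part of an irreducible unitary module lies in an Arthur packet. In particular it is unitary.
\item Let $Z$ be irreducible, unitary and of good parity. An irreducible module $(z_1)_{s_1}\times\dots\times(z_r)_{s_r}\rtimes Z$ with $0<s_i<\half$ is unitary if and only if each vertex $z$ for which $z\rtimes Z$ is reducible occurs an even number of times among the $z_i$.
\end{enumerate}
\end{theorem}

\subsection{Integral modules}\label{integral}

Let $D_x$ take a module to the generalized $x$-eigenspace of $x_1$, viewed as an $\mathbb H_{N-1}$-module. For an Arthur parameter $\psi=\bigoplus S_{a_i}\boxtimes S_{k_i}$ of good parity put $B_i=\frac{a_i-k_i}2$ and $A_i=\frac{a_i+k_i}2-1$. We use two properties of the packet $\Pi_\psi$.
\begin{enumerate}[\rm (P1)]
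\item Each initial part of a weight of a member of $\Pi_\psi$ is a shuffle of initial parts of weights of the modules $u[a_i,k_i]$.
\item Suppose that all $B_i>0$, and order the intervals $[B_i,A_i]$ by their midpoints. Form $\psi'$ by translating them upward until they lie in that order with gaps between them. Then every member of $\Pi_\psi$ is obtained from a member of $\Pi_{\psi'}$ by moving the intervals back, lowest first, each step from $[B+1,A+1]$ to $[B,A]$ being effected by $D_{A+1}\cdots D_{B+1}$.
\end{enumerate}
The second is part of M{\oe}glin's construction \cite[Section 8]{Xu}, \cite{Atobe}. The first follows as in \cite[Proposition 8.3]{Xu}. Indeed the sum of the members of $\Pi_\psi$ with a given character of the component group is a linear combination of endoscopic transfers of stable characters. These transfer in turn to twisted characters of products of the $u[a_i,k_i]$, and both transfers commute with Jacquet functors.

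\begin{proposition}
An irreducible integral module $X$ is unitary if and only if it is a weakly fair $\Aq$ module.
\end{proposition}

\begin{proof}
Let $X$ be unitary. We may assume that $p-q$ is $0$ or $1$. Indeed if $p-q>1$, induce $X$ cohomologically together with a character of $U(0,p-q)$ whose entries are far from those of $X$. The result is irreducible and unitary \cite{KV}. If it is a weakly fair $\Aq$, then its strings divide into near and far ones. Inducing data in the good range are determined by the Langlands parameter, so $X$ is the module belonging to the near strings.

Take $c=\half$ and $L$ large. Throughout this proof add $\frac{L-1}2$ to all entries, so that $D_xF=FT_x$, where $T_x$ is the translation functor that lowers an entry $x$. Let $\ell_1,\dots,\ell_n$ be the entries of $X$. A weight of $F(X)$ records a sequence of lowerings that ends at a module containing $\chi$. By the subquotient theorem, the entries of such a module are pairs $\nu,-1-\nu$, together with $-\half$ if $n$ is odd. Summing telescopically, we find that the multiset $\{\pm x_i\}$ is the union of the intervals $[-\ell_j,\ell_j]$.

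By Section~\ref{AM}, $F(X)$ lies in some $\Pi_\psi$. Comparing infinitesimal characters, the $\ell_j$ make up the union of the intervals $[\,|B_i|,A_i]$. In particular
\[
n=\sum_{B_i>0}k_i+\sum_{B_i<0}a_i .
\]
Fix an integer $h>\max\ell_j-\min\ell_j$. Since $L$ is large, $F(X\otimes\det^{-h})\ne0$. So some weight of $F(X)$ begins with $nh$ positive numbers, of which $n$ are equal to $\min\ell_j$. Every weight of $u[a_i,k_i]$ begins with $B_i$ and contains a given number at most $k_i$ times. By (P1) we get $n\le\sum_{B_i>0}k_i$, and hence all $B_i$ are positive. Choose $\psi'$ and $\pi'\in\Pi_{\psi'}$ lying over $F(X)$ as in (P2), and let $\ell'_1,\dots,\ell_n'$ be the distinct numbers in the new intervals.

We claim that $\pi'=F(X')$ for a module $X'$ with entries $\ell_j'$. Consider the irreducible modules that have the infinitesimal character of $\pi'$ and are killed by all $D_x$ with $x<0$. They include $\pi'$, by (P1), and all the modules $F(X')$. Among the nontempered segments $[y,x]$, $x+y<0$, in the Langlands data of such a module, the one with least $x$ gives a nonzero $D_x$. So all the segments contain $\pm\half$, and the upper endpoints of the summands of the Langlands parameter are the $\ell_j'$. The module is therefore specified by a set of disjoint pairs among the $\ell_j'$, together with an Iwahori-spherical discrete series whose Jordan blocks are given by the remaining $r$ numbers. By \cite{KL} and the description of the Springer correspondence by symbols \cite{Lusztig84}, there are $\binom r{\lfloor r/2\rfloor}$ such discrete series. Formula \eqref{standard} gives the same count for the modules $X'$. Since $F$ is injective on them, the claim follows.

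Apply the claim and (P2) to the translate of $\psi'$ by any $h>0$. The lowerings that lead back to $\psi'$ pass only through regular infinitesimal characters, so their composite is the twist by $\det^{-h}$. Thus $F(X')$ remains in an Arthur packet when $L$ is increased by $2h$, and so $X'$ is unitary. Salamanca-Riba showed that a unitary module with regular integral infinitesimal character is an $\Aq$ in the good range \cite{SR}. Hence $X'$ is cohomologically induced from unitary modules of groups $U(p_i,q_i)$, one for each interval. By (P1), $T_xX'=0$ unless $x$ is the bottom of an interval. So these modules have full $\tau$-invariant, and they are characters.

Finally, $T_x$ acts on the Euler characteristic of cohomological induction by the Leibniz rule over the factors $U(p_i,q_i)$. A character can absorb an increasing sequence of lowerings only if the sequence begins at its lowest entry and continues consecutively. In a step $T_{A+1}\cdots T_{B+1}$ of (P2), the interval that absorbs $A+1$ must therefore contain $A+1$ and lie above $B$. Because of the order of the intervals, only $[B+1,A+1]$ can do this, and it absorbs the entire sequence. So $X$ is induced from characters with the strings $[B_i,A_i]$, in a weakly fair order.
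\end{proof}

\section{A contraction of the Hecke algebra}

In this section we shall separate the classes of exponents from one another, and describe the modules into which each class decomposes after unitary induction.

\subsection{Separation of classes}\label{separation}

For the positive roots $\alpha=x_i\pm x_j$ and $\alpha=x_i$ put $\Phi_\alpha=(\alpha+1)/\alpha$ and $\Phi_\alpha=(\alpha+c)/\alpha$, respectively. Let $\Phi$ be the product of all these functions. The formula
\begin{equation}\label{crossed}
s_\alpha+1=\Phi_\alpha\,(1+\iota_\alpha)\qquad(\alpha\text{ simple})
\end{equation}
identifies a localization of $\mathbb H_N(c)$ with the crossed product of $\C(x_1,\dots,x_N)$ by a copy $\{\iota_w\}$ of $W$ \cite{Lusztig}. Let $\dagger$ be the conjugate-linear anti-involution that fixes the $x_i$ and inverts the $\iota_w$. A check on generators shows that a form $\langle\ ,\ \rangle$ is invariant if and only if $B=\langle w_0\,\cdot\,,\cdot\rangle$ satisfies
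\begin{equation}\label{bullet}
B(hv,v')=B(v,\Phi h^\dagger\Phi^{-1}v').
\end{equation}

As $c\to\infty$, the element $(\xi+1)/c$ tends to $x_N^{-1}(1+\iota_{x_N})$. We obtain a contracted algebra $\mathbb H_N(\infty)$, for which $\Phi_{x_i}=1/x_i$. A module for it is the same thing as a module for $\mathbb H_N(c)$, provided $\pm c$ are not exponents. We define unitarity and induced forms by taking $c$ larger than all the exponents in absolute value. By continuity, unitarity does not depend on the choice.

\begin{proposition}
Let $\Sigma_0,\dots,\Sigma_r\subset\C$ be stable under negation and conjugation, and suppose that points of different sets never differ by $0$ or $\pm1$. Let $c,c_0,\dots,c_r\in(0,\infty]$, where for each $i$ either $c_i=c$, or $\Sigma_i$ avoids $c$ and $c_i$. There is an equivalence $\boxtimes$ from modules over the algebras $\bigotimes\mathbb H_{N_i}(c_i)$ whose $i$th exponents lie in $\Sigma_i$ to $\mathbb H_N(c)$-modules with exponents in $\bigcup\Sigma_i$. It carries invariant forms to invariant forms, is analytic in families, and commutes with induction in each factor. For the induction of an irreducible module with real exponents by an irreducible unitary module with real exponents, it respects the induced forms up to a real factor.
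\end{proposition}

\begin{proof}
Partition the indices into sets of sizes $N_i$. The roots that involve only one part form a subsystem. Using it and the parameters $c_i$, define $\Phi'$ and embed $\bigotimes\mathbb H_{N_i}(c_i)$ in the crossed product by \eqref{crossed}. Given a module $\pi$, let $\pi'$ be the sum of the generalized weight spaces whose coordinates in the $i$th part lie in $\Sigma_i$. The factors of $\Phi/\Phi'$ are regular and nonzero at these weights. So the $\iota_w$ that shuffle the parts identify the spaces $\pi'$ for different partitions, and $\pi\mapsto\pi'$ is an equivalence, as in \cite[Section 8]{Lusztig}. By \eqref{bullet}, invariant forms correspond under $B'=B(\,\cdot\,,(\Phi/\Phi')\,\cdot\,)$, independently of the partition. Compatibility with induction follows from Frobenius reciprocity and a count of dimensions.

For the last statement, shift the exponents of the unitary module by a small imaginary number, enlarging the $\Sigma_i$ accordingly. The inducing subspace becomes a sum of full generalized weight spaces, so the induced module has only one invariant form, up to a factor. Now let the shift tend to zero.
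\end{proof}

For $t\in[0,\half]$, say that a module has \emph{class $t$} if its exponents lie in $\pm(\half+t)+\Z$. Every irreducible $\mathbb H_N(\half)$-module with real exponents has the form
\[
Z\boxtimes\bigl(\boxtimes_{t>0}\,\pi_t\bigr),
\]
where $Z$ is its good parity part and $\pi_t$ is an irreducible $\mathbb H(\infty)$-module of class $t$.

The classes $0<t<\half$ are \emph{generic}. For these the same argument, applied to a subsystem of type $A$, shows that $\pi\mapsto\pi\rtimes\one$ is an equivalence from type $A$ modules with exponents in $\half-t+\Z$ to modules of class $t$. If $z_s$ has exponents in this coset, then the functors $z_s\rtimes{}$ and $z_{-s}\rtimes{}$ become left and right multiplication by $z_s$.

It follows that the $\mathbb H(\infty)$-module $z_s\rtimes\one$ is irreducible if $2s\notin\Z$. It is irreducible if $2s\in\Z$ too. Indeed we may choose $c\in\{\half,1\}$ incongruent to the exponents modulo $\Z$. Then $z_s\rtimes\one$ is the image under $F$ of a nonintegral degenerate principal series of $U(k,k)$, and these are irreducible \cite{Lee}.

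\subsection{Modules with a large compact factor}\label{compact}

Call a module for $U(r+M,r)$ \emph{small} if its entries are those of $\one_M$ together with $2r$ numbers of absolute value at most $\frac{M-1}2$. Let $F^\sharp$ be the functor of Section~\ref{functor} with $e=0$ and $f=-L$. Then $F^\sharp(\one_M)=\one$, and the parameter $c=\frac{L+M}2$ exceeds all the exponents that arise from small modules. So we may regard $F^\sharp$ as taking small modules to $\mathbb H(\infty)$-modules.

\begin{lemma}
If $L$ is large, then $F^\sharp$ kills no irreducible small module.
\end{lemma}

\begin{proof}
Write the module as in \eqref{standard}. The limit of discrete series $\sigma$ is specified by attaching signs to its entries, and the signs at a repeated entry alternate. There are $M$ more plus signs than minus signs, but only $M$ integral values are available. So plus signs are in excess by one at each value, and $\sigma$ is determined by its entries. The number of irreducible modules with given entries is thus at most the number of multisets of $r$ pairs $(m,\nu)$, $\nu\ge0$, that supply the additional entries. The modules induced from these multisets and $\one_M$ are carried by $F^\sharp$ to standard modules with distinct Langlands data, and these are linearly independent. So $F^\sharp$ is injective on the Grothendieck group.
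\end{proof}

In particular, $u_s\rtimes\one_M$ is irreducible whenever it is small.

\subsection{Deformation of unitary induction}\label{deform}

In this section either $c=\half$ and $Z$ is an irreducible unitary module of class $0$, or $c=\infty$ and $Z=\one$. Let
\[
K_z^Z(s)\colon z_s\rtimes Z\to z_{-s}\rtimes Z
\quad\text{and}\quad
R(s-s')\colon z_s\times z'_{s'}\to z'_{s'}\times z_s
\]
be the standard intertwining operators. They are built from the elements $s_\alpha+1-\Phi_\alpha$, which satisfy the braid relations. In particular the operator $K_z$ for $z'_{s'}\rtimes Z$ factors as
\begin{equation}\label{factor}
R(s+s')\,K_z^Z(s)\,R(s-s').
\end{equation}

For imaginary $s\neq0$ the operator $K^Z_z(s)$ is a multiple of a unitary operator, so its width at $0$ is zero. Normalize $K$ and $R$ by real rational functions so that they are everywhere regular and nonzero. We can arrange that $K_z^Z(0)$ is an involution $N_z$, equal to $1$ if it is scalar, that opposite operators $R(0)$ are mutually inverse, and that $R(0)=1$ when $z=z'$. When $c=\half$,
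\begin{equation}\label{scalar}
N_z=1\quad\Longleftrightarrow\quad z\rtimes Z\text{ is irreducible}.
\end{equation}
Indeed if $N_z=1$, then $z_s\rtimes Z$ is unitary for small $s>0$, and Section~\ref{AM} applies.

List vertices in a fixed order, so that equal ones are adjacent. The product of normalized operators that reverses all the parameters of
\begin{equation}\label{product}
(z_1)_{s_1}\times\dots\times(z_r)_{s_r}\rtimes Z
\end{equation}
defines an invariant form, which we call the \emph{deformed form}. At $s=0$ it is the induced inner product composed with the operators $N_{z_i}$, and equal operators cancel in pairs. The form is nondegenerate wherever all the factors are invertible. Using (S1) and Section~\ref{AM} we obtain the following.
\begin{enumerate}[\rm (D1)]
\item Suppose that $0\le s_i<1$, that $(z_i)_s\rtimes Z$ is irreducible for $0\le s\le s_i$, and that for $i\ne j$ we have $s_i+s_j<1$ if $z_i=z_j$, and $s_i+s_j<\frac32$ otherwise. Then the deformed form is positive.
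\item Let $c=\half$. Suppose that $0\le s_i\le\half$, that $s_i<\half$ if $z_i$ is bad, and that $s_i+s_j<1$ if $i\neq j$ and $z_i=z_j$. Then the deformed form is positive if each $z$ with $z\rtimes Z$ reducible occurs an even number of times. Otherwise it is indefinite.
\end{enumerate}

\begin{lemma}
Let $c=\half$, let $z$ be bad, and suppose that $w\rtimes Z$ is irreducible for all neighbors $w$ of $z$. The width of $K_z^Z$ at $\half$ is zero if $z_{1/2}\rtimes Z$ is irreducible, and one otherwise.
\end{lemma}

\begin{proof}
By \eqref{factor} and \eqref{scalar}, the modules $z^N\times z^S\rtimes Z$ and $z^E\times z^W\rtimes Z$ are irreducible. By (S2) they are the composition factors of $z_{1/2}\times z_{1/2}\rtimes Z$. So if $z_{1/2}\rtimes Z$ is reducible, it has a composition factor $Z'$ with
\[
z_{1/2}\rtimes Z'\cong z^N\times z^S\rtimes Z .
\]
Compute the width of $K_z$ at $\half$ for this module by \eqref{factor}. On the right side all the operators $R$ are invertible, so we get the width for $Z$. On the left side $K_z^{Z'}$ is invertible, so we get the width of the operator $R$ for $z_{1/2}\times z_{-1/2}$. This is one; a proof within type $A$ is given in Section~\ref{squarefree}.
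\end{proof}

\subsection{Monomials}\label{monomials}

For a vertex $z$ and $0<t\le\half$ put
\[
z(t)=\begin{cases}z_t&z\text{ good}\\ z_{t-1/2}&z\text{ bad,}\end{cases}
\qquad
s_z(t)=\begin{cases}t&z\text{ good}\\ \half-t&z\text{ bad.}\end{cases}
\]
A \emph{monomial} of class $t$ is a finite product $\m=\prod z(t)^{\m(z)}$. When $t=\half$ we require that $\m(z)\le1$ for good $z$. Distinct monomials have distinct Langlands data. We also regard $\m$ as an element of the free abelian group $\Gamma$ on the vertices.

A \emph{multiplier} of class $\half$ is a product of bad vertices. A multiplier of generic class $t$ is a product of complementary series $z_s\times z_{-s}$ with $s=s_z(t)$. Any product of multipliers is irreducible and unitary.

\begin{proposition}
The $\mathbb H(\infty)$-modules $\m\rtimes\one$ are irreducible and unitary. If $\pi$ has class $t>0$, then there is a multiplier $U$ of class $t$ such that all composition factors of $U\rtimes\pi$ are of this form.
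\end{proposition}

\begin{proof}
Unitarity follows from (D1), and irreducibility for generic $t$ from (S1). For $t=\half$ write $\m\rtimes\one=F^\sharp(\tau\rtimes\one_M)$, where $\tau$ is a product of characters, $M$ is large and $L+M$ is even. Then $\tau\rtimes\one_M$ is integral. It suffices to show that its images under the functors with $c=\half$ are irreducible, for all large values of their parameter $L$.

Build up such an image from $F(\one_M)$ one factor at a time. By Section~\ref{compact}, $u_s\rtimes F(\one_M)$ is irreducible for $0\le s\le\half$, for the vertices $u$ that occur and for their neighbors. If a partial product is irreducible, then it is unitary by (D1). By \eqref{factor}, all the relevant involutions $N_u$ are trivial for it, and $K_u$ has width zero at $\half$ unless $u_{1/2}$ has already been used. So the next partial product is irreducible, by \eqref{scalar} or by the lemma.

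For the second statement, $\pi$ is an integral combination of modules induced from segments $u[a,1]_\nu$ with $\nu\ge0$. If $\nu=0$, the segment is a monomial. Otherwise write $\nu=s+\frac{k-1}2$ with $0<s\le\half$. By (S3) and induction on $\nu$, the segment acts on the Grothendieck group as a Laurent polynomial in the $z(t)$. When $t=\half$ only bad vertices occur in the denominator, and (S2) eliminates the squares of good ones. Now clear denominators.
\end{proof}

The determinant in (S3) only rearranges entries. So if $\pi$ comes from a module with entries in $[-R,R]$, then we can choose $U$ so that it and all the resulting monomials involve only vertices in range. The proof also shows that products of such monomials in distinct classes, induced with $\one_M$, are irreducible unitary modules of the real group when $M$ is as in Section~\ref{statement}.

For each vertex define
\[
r_z=z^N+z^S-z^E-z^W\in\Gamma .
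\]
Let $P$ be the homomorphism on $\Gamma$ that sends a vertex to the Laurent polynomial $\sum\zeta^x$, summed over the coordinates of one of its weights. It kills the $r_z$. Modulo the $r_z$, the group $\Gamma$ is generated by the vertices $u[a,1]$, whose images under $P$ are independent, even modulo $2$. So the $r_z$ form a basis for the kernel of $P$, and likewise modulo $2$.

Let $\gamma$ be the difference of two monomials of class $t$ with the same central character, and split it into its good and bad parts $\gamma'$ and $\gamma''$. If $t$ is generic, then $P(\gamma')+\zeta^{1/2}P(\gamma'')=0$. Both polynomials are symmetric under $\zeta\mapsto\zeta^{-1}$, so both vanish, and
\begin{equation}\label{latticeA}
\gamma=\sum y_z\,r_z\qquad(y_z\in\Z).
\end{equation}
For $t=\half$, let $\Gamma_0$ be generated by $2\Gamma$ and the elements $w^N+w^S$ and $w^E+w^W$ with $w$ good. Then
\begin{equation}\label{latticeB}
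\gamma\equiv\sum_{z\text{ bad}}y_z\,r_z\pmod{\Gamma_0}
\end{equation}
for unique $y_z\in\Z/2$. Indeed in this case $(\zeta^{1/2}+\zeta^{-1/2})P(\gamma')+2P(\gamma'')=0$, so $\gamma'\equiv\sum y_zr_z$ modulo $2$. After subtracting this sum and suitable multiples of the elements $2w-w^N-w^S$, we are left with an element of the kernel of $P$ that involves only bad vertices. This is a combination of the $r_w$ with $w$ good. In both cases, if the monomials are in range, then so are the $z$ with $y_z\ne0$.

\section{Generic classes}

In this section we fix a generic class $t$ and determine the unitary $\mathbb H(\infty)$-modules of that class. We regard them as type $A$ modules, and we abbreviate $z(t)$ to $z$. The multiplier belonging to $z$ then takes $\pi$ to $z\times\pi\times z$.

\subsection{Products with a Speh module}

We recall some results of Kang, Kashiwara, Kim and Oh \cite[Sections 3.1, 3.2 and 4.1]{KKKO}. They apply to our modules through the isomorphism of \cite{BK}, because $z\times z$ is irreducible. For irreducible $\pi$, let $d(z,\pi)$ be the width at $x=0$ of the intertwining operator $z_x\times\pi\to\pi\times z_x$. There are integers $\Lambda(z,\pi)$ and $\Lambda(\pi,z)$, with sum $2d(z,\pi)$, such that the following hold.
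\begin{enumerate}[\rm (K1)]
\item The module $z\times\pi$ is irreducible if and only if $d(z,\pi)=0$. It has length two if $d(z,\pi)=1$.
\item If $\omega$ is a composition factor of $\pi_1\times\pi_2$, then $\Lambda(z,\omega)\le\Lambda(z,\pi_1)+\Lambda(z,\pi_2)$, with equality if the product is irreducible. The same holds for $\Lambda(\,\cdot\,,z)$.
\item The head and the socle of $z\times\pi$ are irreducible, each determines $\pi$, and they are distinct if $d(z,\pi)>0$. On the head, $\Lambda(z,\cdot\,)$ equals $\Lambda(z,\pi)$, and on every other composition factor it is strictly smaller. The same holds for the socle and $\Lambda(\,\cdot\,,z)$.
\end{enumerate}
The \emph{support} of $\pi$ is the set of $z$ with $d(z,\pi)>0$. It is finite by (S1) and (K2). If $\pi$ comes from a module with entries in $[-R,R]$, then for the same reason its support is in range.

\subsection{Squarefree modules}\label{squarefree}

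\begin{defn}
An irreducible module $\pi$ is \emph{squarefree} if, for every $z$, no composition factor of $z\times\pi$ has $z$ in its support.
\end{defn}

If all the modules $z\times\pi\times z$ are semisimple, then $\pi$ is squarefree. Indeed for a composition factor $\omega$ of $z\times\pi$, the module $\omega\times z$ is then semisimple, with irreducible socle. By (K2), the composition factors of the product of a monomial with a squarefree module are squarefree.

If $\pi$ has empty support, then it is a monomial. Indeed by Section~\ref{monomials} its product with a suitable monomial is a monomial, and we may cancel by (S3).

\begin{lemma}
Let $\pi$ be squarefree, and let $z$ lie in its support.
\begin{enumerate}[\rm (i)]
\item If $z^N$ is not in the support, then $d(z,\pi)=1$.
\item Let $\m$ be a monomial that involves every other vertex of the support, but not $z$. Then some composition factor of $\m\times\pi$ has support $\{z\}$.
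\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=u[a,k]$. There is a segment $\Delta$ of length $a$ such that $z^N$ is a composition factor of $z\times\Delta$. Under the symmetric group $z\times\Delta$ is multiplicity free, with types $(a+j,a^{k-1},a-j)$. The usual calculation with Jucys--Murphy elements shows that, at relative shift $x$, consecutive eigenvalues of the intertwining operator have ratio $\pm(x-h_j)/(x+h_j)$, where $h_j=j+\frac{k+1}2$. The $h_j$ are distinct, so $d(z,\Delta)\le1$. The irreducible module $\pi\times z^N$ is a composition factor of $\omega\times\Delta$ for some composition factor $\omega$ of $z\times\pi$. Therefore
\[
d(z,\pi)=d(z,\pi\times z^N)\le d(z,\omega)+d(z,\Delta)\le1 .
\]

In (ii) all the composition factors have support within $\{z\}$. Suppose that all are monomials, and let $h$ be the head of $z\times\pi$. In the Grothendieck ring $\m h$ is a sum of monomials divisible by $z$. So $h=zg$ for some virtual module $g$, by (S3). Consider the irreducible modules $\omega$ in $g$ with the largest $\Lambda(z,\omega)$. By (K3) the heads of the modules $z\times\omega$ do not cancel in $zg$. So they equal $h$, and $\pi$ occurs in $g$. Next choose $\omega$ in $g$ with the largest $\Lambda(\omega,z)$. For the same reason the socle of $z\times\omega$ is $h$. Hence $\Lambda(h,z)=\Lambda(\omega,z)\ge\Lambda(\pi,z)$, which contradicts (K3).
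\end{proof}

Let $z^*$ be $z_{t-1}$ if the vertex $z$ is good, and $z_{t+1/2}$ if it is bad. Its parameter has absolute value $1-s_z(t)$. By (S1) and (S2) it is squarefree, its support is $\{z\}$, and
\[
zz^*=z^Nz^S+z^Ez^W .
\]
So $d(z,z^*)=1$, as was asserted in Section~\ref{deform}. Extend $\Lambda(w,\cdot\,)$ additively from monomials to $\Gamma$. By (K2) and (K3),
\begin{equation}\label{dual}
\Lambda(w,r_z)=0\quad\text{if }w\ne z,\qquad\Lambda(z,r_z)=\pm2 .
\end{equation}

Every squarefree module $\omega$ with support $\{z\}$ is the product of $z^*$ with a monomial not involving $z$. Indeed $d(z,\omega)=1$, so $z\omega$ is a sum of two monomials. For $w\ne z$ the function $\Lambda(w,\cdot\,)$ takes the same value on both, while the values of $\Lambda(z,\cdot\,)$ differ by $2$. By \eqref{latticeA} and \eqref{dual} the monomials differ by $r_z$, and the assertion follows. In particular $\omega$ is unitary, by (D1).

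\subsection{Unitarity of squarefree modules}\label{genericunitary}

\begin{proposition}
Every squarefree module $\pi$ is unitary. Let $U$ be a multiplier that involves the whole support of $\pi$. Then the monomials in $U\rtimes\pi$, taken modulo $2$, affinely span a coset of the subspace generated by the $r_z$ with $z$ in the support.
\end{proposition}

\begin{proof}
If $z$ is not in the support, then $\Lambda(z,\cdot\,)$ is constant on the monomials, by (K2). So $r_z$ does not occur in their differences. If $z$ is in the support, then part (ii) of the lemma and the preceding paragraph produce two monomials that differ by $r_z$. This proves the second statement.

We prove unitarity by induction on $\sum_zd(z,\pi)$. Choose $z=u[a,k]$ in the support with $k$ maximal, so that $d(z,\pi)=1$. Then $z\times\pi\times z$ has two composition factors, and the values of $\Lambda(z,\cdot\,)$ on them differ by $2$. Both are unitary, by induction. We must show that their signed multiplicities $\eta_1$ and $\eta_2$ are equal.

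Let $U'$ be the product of the multipliers belonging to the other vertices of the support. The composition factors of $U'\rtimes\pi$ are monomials and modules $z^*\times\m$, and all of these are unitary. Let $\mu$ and $\eta$ be the total multiplicity and the total signed multiplicity of those of the second kind. By the lemma, $\mu>0$. Now apply the multiplier belonging to $z$. The monomials in which $z$ occurs exactly once come from the modules $z^*\times\m$, each of which gives one monomial for each of the two values of $\Lambda(z,\cdot\,)$. So for each value their total signed multiplicity is $\eta$. Applying the multipliers in the other order, we find that these totals are $\eta_1\mu$ and $\eta_2\mu$. Hence $\eta_1=\eta_2$.
\end{proof}

\section{The unitary dual}

In this final section we shall compute the signs that appear when the classes are put back together, and deduce the theorem.

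\subsection{Computation of the signs}\label{signs}

Let $c$ and $Z$ be as in Section~\ref{deform}. Choose monomials $\m_t$ in finitely many classes $t>0$, and give $Z$ and the modules $\m_t\rtimes\one$ their positive forms. Section~\ref{separation} provides a \emph{product form} on the irreducible module
\[
Z\boxtimes\bigl(\boxtimes_t(\m_t\rtimes\one)\bigr)\cong\Bigl(\prod_t\m_t\Bigr)\rtimes Z .
\]

\begin{proposition}
There are a homomorphism $\alpha\colon\Gamma\to\Z/2$, which is zero if $c=\infty$, and a biadditive map $\beta\colon\Gamma\times\Gamma\to\Z/2$, independent of $c$ and $Z$, such that the product form is a positive multiple of $(-1)^\varepsilon$ times the deformed form, where
\begin{equation}\label{epsilon}
\varepsilon=\sum_t\alpha(\m_t)+\sum_{t<t'}\beta(\m_t,\m_{t'}).
\end{equation}
They have the following properties.
\begin{enumerate}[\rm (i)]
\item If $z$ is good, then $\beta(r_z,\m)=\m(z)$ and $\beta(\m,r_z)=0$. If $z$ is bad, then $\beta(r_z,\m)=0$ and $\beta(\m,r_z)=\m(z)$.
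\item The maps $\alpha$ and $\beta(\m,\cdot\,)$ vanish on $\Gamma_0$. In particular $\alpha(r_z)=0$ for good $z$.
\item Let $c=\half$, let $z$ be bad, and suppose that $w\rtimes Z$ is irreducible for all its neighbors $w$. Then $\alpha(r_z)=1$ if and only if $z_{1/2}\rtimes Z$ is reducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Write the module as in \eqref{product} and move the $s_i$ to generic nearby values. The inducing subspace $E$ is then a sum of full generalized weight spaces, and an invariant form is determined by the restriction to $E$ of the form $B$ in \eqref{bullet}.

For the form defined by the unnormalized intertwining operator, this restriction is the tensor product of fixed forms on the $z_i$ and on $Z$. This is because the operator is right multiplication by the shortest representative of the coset of $w_0$, plus terms from other cosets. So for the deformed form the restriction is this tensor product multiplied by the normalizing functions. There is one of these for each $i$, depending on $z_i$, $s_i$ and $Z$, and one for each pair $i<j$, which does not depend on $Z$.

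The same description applies to each $\m_t\rtimes\one$. In passing to the product form we must also divide by $\Phi/\Phi'$. Its factors can be grouped into one for each $i$ and one for each pair $i<j$ in different classes. Each group is symmetric under the Weyl group of the Levi subalgebra, so it acts on $E$ as a scalar. The normalizing functions for pairs in the same class are common to the two forms. Thus the ratio of the two forms is a product of terms attached to single factors and terms, independent of $Z$, attached to pairs in different classes. The cases of one and two factors show that these terms are regular and nonzero as long as the classes are positive and distinct. So their signs depend only on the vertices and on the order of the classes. This proves \eqref{epsilon}.

For (i) take $c=\infty$, distinct generic classes $t$ and $t'$, and any vertex $w$. Consider $z^*\times w(t')\rtimes\one$, with $z^*$ of class $t$. After we apply the multiplier belonging to $z$, two monomials of class $t$ appear, both with signed multiplicity one, and they differ by $r_z$. So the module is unitary if and only if $\beta(r_z,w)=0$ when $t<t'$, or $\beta(w,r_z)=0$ when $t>t'$. On the other hand it is unitary by (D1), unless $w=z$ and $s_z(t')>s_z(t)$. In that case we have crossed a point of width $d(z,z^*)=1$, so it is not unitary. This is (i).

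For (ii) let $w$ be good and let $t$ tend to $\half$ from below. The product of the positive form on $w(t)^2\rtimes\one$ with the form on $Z$, or with that on a monomial of smaller class, is positive, since $\varepsilon=0$. The same is then true for the Jantzen quotients at $t=\half$. Their composition factors come from the monomials $w^Nw^S$ and $w^Ew^W$, whose deformed forms are positive. So $\varepsilon$ vanishes for these too.

For (iii), the argument for (i) shows that $\alpha(r_z)=0$ if and only if $z_s\rtimes Z$ is unitary for $\half<s<1$. This family is unitary for $s<\half$, so the lemma in Section~\ref{deform} applies.
\end{proof}

\subsection{The class one half}\label{halfclass}

Let $X$ and $M$ be as in Section~\ref{statement}, and let $L$ be large with $L+M$ even. From now on we identify $u(m,k)$ with $u[m+L,k]$; the two notions of good vertex then agree. Put $\pi=F^\sharp(X^\sharp)$ and choose a multiplier $U$ in range as in Section~\ref{monomials}. Let $\mu(\m)$ and $\eta(\m)$ be the multiplicities and signed multiplicities of the monomials in $U\rtimes\pi$. Fix one of these monomials as a base point, and define $y_z(\m)$ by \eqref{latticeB}. For a set $C$ of bad vertices in range put $y_C=\sum_{z\in C}y_z$.

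\begin{proposition}
The identity $\eta=\pm(-1)^{y_C}\mu$ holds, with a constant sign, if and only if $X^\sharp$ is unitary and $z\rtimes X^\sharp$ is irreducible for all $z\in C$.
\end{proposition}

\begin{proof}
We shall show that both statements are equivalent to the unitarity of the irreducible module
\[
Y=\Bigl(\prod_{z\in C}z_{1/4}\Bigr)\rtimes X^\sharp .
\]
For the second, apply the functors with $c=\half$ and both parts of the theorem in Section~\ref{AM}, remembering that $X^\sharp$ is integral.

For the first, the composition factors of $U\rtimes Y$ are unitary by Section~\ref{monomials}, and $F^\sharp$ kills none of them. So we may compute their signed multiplicities in $\mathbb H(\infty)$. By parts (i) and (ii) of the proposition in Section~\ref{signs}, they are $(-1)^{y_C(\m)}\eta(\m)$, up to a common sign.
\end{proof}

Suppose that $X^\sharp$ is unitary. Taking $C$ empty, we may normalize the form so that $\eta=\mu$. Then $y_C$ is constant if and only if $z\rtimes\pi$ is irreducible for all $z\in C$. So the monomials in $U\rtimes\pi$, taken modulo $\Gamma_0$, affinely span a coset of the subspace generated by those $r_z$ for which $z$ is bad and in range and $z\rtimes\pi$ is reducible. We call this set of vertices the \emph{support} of $\pi$.

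\subsection{Proof of the classification}\label{proof}

Take $c=\half$ and $L$ large, and write $F(X)=Z\boxtimes(\boxtimes_t\pi_t)$. Characters of different classes in \eqref{standard} can be interchanged, so $X$ is a quotient of the module induced from $X_0$ and the pairs of positive class. It follows that $Z=F(X_0)$, and that $\pi_t$ is the Langlands quotient determined by the pairs of class $t$. In particular $\pi_{1/2}=F^\sharp(X^\sharp)$.

We shall prove that $X$ is unitary if and only if (a) holds and (b)--(d) hold at the vertices in range. Since $R$ may be enlarged, this proves the theorem. Only finitely many reducible modules are involved, so we may assume that $F$ kills none of their composition factors. Then for $t>0$ a vertex $z$ in range lies in the support of $\pi_t$ exactly when $s_z(t)$ is a reducibility point of $z$. The only other reducibility points are the points $s=0$ of good vertices $w$ for which $w\rtimes Z$ is reducible. We assign these to the class $t=0$.

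Suppose that $X$ is unitary. Then $X_0$ is unitary by Section~\ref{AM}. Unitary induction from $F(X)$ is semisimple, so the $\pi_t$ of generic class are squarefree for all large $L$, which is condition (b). We may therefore assume, in proving either implication, that $X_0$ is unitary and that (b) holds.

Choose multipliers $U_t$ in range that involve the supports and reduce the $\pi_t$ to monomials. In the generic classes the signed multiplicities equal the ordinary ones, by Section~\ref{genericunitary}. Apply Section~\ref{width} to $(\prod U_t)\rtimes F(X)$, using Section~\ref{separation}, (D2) and \eqref{epsilon}. We find that $F(X)$ is unitary if and only if the following two statements hold as the $\m_t$ run independently through the monomials in the modules $U_t\rtimes\pi_t$.
\begin{enumerate}[\rm (A)]
\item If $w\rtimes Z$ is reducible, then $\sum_t\m_t(w)$ is even.
\item $(-1)^\varepsilon\eta(\m_{1/2})=\pm\mu(\m_{1/2})$, with a constant sign.
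\end{enumerate}

Suppose that (B) holds, and fix the $\m_t$ with $t<\half$. By \eqref{latticeB} and part (ii) of the proposition in Section~\ref{signs}, $\varepsilon$ is then a constant plus $y_C(\m_{1/2})$, for some $C$. So $X^\sharp$ is unitary, by Section~\ref{halfclass}. In view of Section~\ref{integral} we may now assume (a) as well. Then $\eta=\mu$, and (B) says that $\varepsilon$ is constant.

The functions in (A) and (B) are affine in each variable $\m_t$, with values in $\Z/2$. So we may replace each set of monomials by its affine span, which we computed in Sections~\ref{genericunitary} and~\ref{halfclass}. That is, we may add $r_z$ to $\m_t$ freely, for $z$ in the support of $\pi_t$. Doing so changes the parity of $\m_t(w)$ exactly when $w$ is a neighbor of $z$.

In particular (A) implies that no neighbor of a bad vertex in a support induces reducibly with $Z$. For such a bad vertex we then have $\alpha(r_z)=\delta(z)$. By the proposition in Section~\ref{signs}, statements (A) and (B) together say that, whenever a vertex $z$ has a reducibility point in the class $t\ge0$, the number
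\begin{equation}\label{count}
\sum_{t'>t}\m_{t'}(z)\quad(z\text{ good}),
\qquad
\delta(z)+\sum_{0<t'<t}\m_{t'}(z)\quad(z\text{ bad})
\end{equation}
is even for all choices of the monomials.

The parities of these numbers are independent of the choices if and only if there is no good vertex with a reducibility point in a class $t$ that has a neighbor with a reducibility point in a class $t'>t$. The two points would be $t$ and $\half-t'$. So this is condition (c).

It remains to evaluate \eqref{count} for one choice. Take for $\m_{t'}$ the composition factor whose Langlands data are the union of those of $U_{t'}$ and $\pi_{t'}$. Write $z=u(m,k)$, and let $s$ be the reducibility point. In both cases the sum in \eqref{count} runs over the positive classes with $s_z(t')>s$. We count the pairs $(m,\nu)$ in the Langlands data of $\m_{t'}$ with $|\nu-\frac k2|<\half$.

If $t'$ is generic, then a factor $u(m,k')(t')$ has exactly one value of $\nu$ in each interval $(\frac{i-1}2,\frac i2)$ with $1\le i\le k'$. So it contributes none, one or two pairs according as $k'<k$, $k'=k$ or $k'>k$. These pairs satisfy $|\nu-\frac k2|=\half-s_z(t')$. If $t'=\half$ and $z$ is good, then the same count holds, with $\nu=\frac k2$. If $t'=\half$ and $z$ is bad, then there are no such pairs. Each multiplier contributes every positive $\nu$ an even number of times. Finally $\delta(z)=0$ for good $z$, by Section~\ref{separation}. Therefore \eqref{count} is congruent to $n(z,s)$ modulo $2$, and we arrive at condition (d).

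The conditions that we have obtained do not depend on $L$. By Section~\ref{functor}, they are necessary and sufficient for the unitarity of $X$. \qed

\begin{remark}
Every condition in the theorem can be decided from characters alone. For a generic class, Section~\ref{monomials} expresses the character of $\pi_t$ as a Laurent polynomial in the $z(t)$ with nonnegative coefficients. The argument of Section~\ref{squarefree} shows that the support consists of the variables in its denominator, and condition (b) says that this denominator is squarefree.
\end{remark}

\begin{remark}
For $U(1,1)$ take $X=u(m,1)_\nu\rtimes\one$ nonintegral, with $\nu>0$. Every good vertex has the reducibility point $0$. There is a good vertex $u(m,k)$ with $|\nu-\frac k2|<\half$ unless $u(m,1)$ is bad and $\nu<\half$. So (d) leaves exactly the complementary series, which appear in the second family of \cite{BHS}.

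For $U(l+2,2)$ take $u=u(0,1)$ and $X=u_{\nu_1}\times u_{\nu_2}\rtimes\one_l$, with $0<\nu_2<\half<\nu_1$ generic. The distance from $\nu_1$ to $\Z$ is a reducibility point of $u$, and (d) requires $\nu_2$ to be smaller than this distance. This cuts out the row of triangles found by Knapp and Speh \cite{KS}.
\end{remark}

\end{document}
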